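\documentclass[12pt]{article}
\usepackage{latexsym, amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \cC {\mathcal C}
\def \cF {\mathcal F}
\def \cM {\mathcal M}
\def \cT {\mathcal T}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Linear extension operators for Sobolev spaces on weighted graphs, and the Johnson--Lindenstrauss extension theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-50pt}

\begin{abstract}
Let $1<p<\infty$ and let $f$ be a function on $k$ of the vertices of a finite weighted graph. We ask how much is lost, in the $\dot W^{1,p}$-seminorm, by requiring the extension of $f$ to the other vertices to depend linearly on $f$. On trees the loss is known to be bounded. We prove that over all graphs and all weights its exact order of magnitude is
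$$ \left( \log k / \log\log k \right)^{|1/2-1/p|}, $$
and that it remains bounded on planar graphs and on every proper minor-closed family. The operator is built from reversible random walks whose running times are selected by entropy. The same construction brings the Lipschitz extension theorems of Johnson--Lindenstrauss and Marcus--Pisier to their optimal form. In particular, a Lipschitz map from $k$ points of any metric space into a Hilbert space extends to the whole space with a loss of $O(\sqrt{\log k/\log\log k})$, which matches the known lower bound.
\end{abstract}

\section{Introduction}
\label{sec1}

Let $G=(V,E)$ be a finite connected graph whose edges carry weights $W_e>0$. Orient the edges arbitrarily, and write $\nabla F(e)=F(y)-F(x)$ when $e$ leads from $x$ to $y$. For $1<p<\infty$ and $F:V\to\RR$ set
$$ \|F\|_{\dot W^{1,p}(V)}=\left(\sum_{e\in E}W_e|\nabla F(e)|^p\right)^{1/p}. $$
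Fix an arbitrary non-empty subset $\partial V\subseteq V$, to be called the {\it boundary}. The trace seminorm of $f:\partial V\to\RR$ is
$$ \|f\|_{\dot W^{1,p}(\partial V)}=\min\left\{\|F\|_{\dot W^{1,p}(V)}\, ;\, F|_{\partial V}=f\right\}. $$
A {\it linear extension operator} is a linear map $T:\RR^{\partial V}\to\RR^V$ such that $(Tf)|_{\partial V}=f$ for all $f$. Its norm $\|T\|$ is taken with respect to these two seminorms. We call $T$ a {\it Markov} extension operator if
$$ Tf(x)=\sum_{z\in\partial V}\nu_x(z)f(z) \qquad\qquad (x\in V) $$
for some probability measures $\nu_x$ on $\partial V$. Throughout, $q=p/(p-1)$, the letter $k$ denotes an integer with $k\geq16$, and
$$ L_k=\frac{\log k}{\log\log k}. $$
Our main theorem determines how large the best linear extension operator can be.

\begin{theorem} Let $1<p<\infty$.
\begin{enumerate}
\item For any weighted graph and any boundary with $\#\partial V\leq k$, there is a Markov extension operator $T$ with
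$$ \|T\|\leq C\sqrt{\max\{p,q\}}\cdot L_k^{|1/2-1/p|}, $$
where $C$ is a universal constant.
\item There are a weighted graph and a boundary with $\#\partial V\leq k$ for which every linear extension operator $T$ satisfies
$$ \|T\|\geq c_p\cdot L_k^{|1/2-1/p|}, $$
where $c_p>0$ depends only on $p$.
\end{enumerate}
\label{thm_main}
\end{theorem}

Neither the weights nor the number of vertices enter the bound. The exponent is the one in Lewis' theorem \cite{L} that any $d$-dimensional subspace of $L_p$ is the range of a projection of norm at most $d^{|1/2-1/p|}$. Thus $L_k$ plays the part of a dimension.

\medskip Fefferman and Klartag \cite{FK} treated the case of a complete binary tree whose boundary is its set of leaves and whose weights depend only on the depth. They found a Markov extension operator whose norm is bounded in terms of $p$. They conjectured that for $p\neq2$ no such bound holds for general weights on the tree, and they pointed to a connection with complemented subspaces of $\ell_p^n$. Carruth and Israel \cite{CI} related the tree problem to Sobolev extension in the plane. Recently Yang, Yuan and Zhao \cite{YYZ} disproved the conjecture, by constructing uniformly bounded operators on all weighted trees. Theorem \ref{thm_main} shows that the conjectured phenomenon does occur on graphs, for every $p\neq2$, and the proof shows that a badly complemented subspace of $\ell_p^n$ is responsible. One may also say precisely which minor-closed families exhibit it.

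\begin{corollary} Let $1<p<\infty$. If $G$ does not have the complete graph on $\kappa$ vertices as a minor, then for any weights and any boundary there is a linear extension operator of norm at most $C\kappa^2$, where $C$ is universal. Hence for $p\neq2$, a minor-closed family of graphs admits uniformly bounded linear extension operators, for all weights and boundaries, if and only if it is not the family of all graphs.
\label{cor_minor}
\end{corollary}

The first assertion covers trees and planar graphs. It is a short consequence of a theorem of Lee and Naor \cite{LN} and a duality argument. For general graphs the same two ingredients give the bound $CL_k$. To reach the correct exponent we need a new estimate, and that estimate also applies to Lipschitz maps.

\begin{theorem} Let $1\leq p<\infty$ and $1<r<\infty$, and put
\begin{equation} \gamma=\frac1{\min\{p,2\}}-\frac1{\max\{r,2\}},\qquad C_{p,r}=C\left(\frac{\max\{p-1,1\}}{\min\{r-1,1\}}\right)^{1/2}, \label{eq_gamma}\end{equation}
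where $C$ is a suitable universal constant. Let $\cM$ be an $L_p$-space or, when $p=1$, an arbitrary metric space. Let $S\subseteq\cM$ have at most $k$ points. Then any $1$-Lipschitz map from $S$ to an $L_r$-space extends to $\cM$ with Lipschitz constant at most $C_{p,r}L_k^\gamma$.

When $r=2$ and $1\leq p\leq2$, this bound is optimal up to a universal constant.
\label{thm_lip}
\end{theorem}

For an arbitrary metric space and $r=2$, Johnson and Lindenstrauss \cite{JL} obtained the bound $C\sqrt{\log k}$. Their dimension-reduction lemma was devised for this purpose. For $1<p<2$ and $r=2$, Marcus and Pisier \cite{MP} obtained $C_p(\log k)^{1/p-1/2}$. The lower bound in Theorem \ref{thm_lip} is not new; see Makarychev and Makarychev \cite{MM}, who build on \cite{JL,JLS}. To our knowledge, the gap of a power of $\log\log k$ between the upper and the lower bounds has remained open until now. For $p<2<r$, a bound with the exponent $1/p-1/r$ is what a conjecture of Naor and Rabani \cite{NR} predicts for Lebesgue spaces.

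\medskip The case $r=p$ of Theorem \ref{thm_lip} yields a formula for the trace seminorm that involves only pairs of boundary points. For trees, such a formula with bounded distortion is proved in \cite{YYZ}.

\begin{corollary} Let $1<p<\infty$. For any weighted graph with $\#\partial V\leq k$ there are numbers $\omega_{zw}\geq0$, indexed by the pairs $\{z,w\}\subseteq\partial V$, such that for all $f:\partial V\to\RR$,
$$ \|f\|_{\dot W^{1,p}(\partial V)}\leq\Bigg(\sum_{\{z,w\}}\omega_{zw}|f(z)-f(w)|^p\Bigg)^{1/p}\leq2C_{p,p}L_k^{|1/2-1/p|}\|f\|_{\dot W^{1,p}(\partial V)}. $$
\label{cor_pairs}
\end{corollary}

In order to prove the upper bounds we pass to a dual problem, in which a single vector-valued function is to be extended, and the gradient of the extension has to be small only on average. Note that a linear extension operator acts on vector-valued functions as well.

\begin{theorem} Let $p,r,\gamma$ and $C_{p,r}$ be as in Theorem \ref{thm_lip}. Let $X$ be an $L_p$-space or, when $p=1$, an arbitrary Banach space, and let $Y$ be an $L_r$-space. Let $G=(V,E)$ be a finite connected graph with $\#\partial V\leq k$, and let $\ell_e,\mu_e>0$ for $e\in E$. Suppose that $\Phi:V\to X$ and $f:\partial V\to Y$ satisfy
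\begin{equation} \|\nabla\Phi(e)\|\leq\ell_e\quad(e\in E),\qquad\quad\|f(z)-f(w)\|\leq\|\Phi(z)-\Phi(w)\|\quad(z,w\in\partial V). \label{eq_hyp}\end{equation}
Then there is a Markov extension operator $T$ such that
\begin{equation} \sum_{e\in E}\mu_e\frac{\|\nabla Tf(e)\|}{\ell_e}\leq C_{p,r}L_k^\gamma\sum_{e\in E}\mu_e. \label{eq_avg}\end{equation}
\label{thm_avg}
\end{theorem}

The idea is to run a reversible random walk, and then to read off $f$ at the nearest boundary point. Two things may go wrong: the walk may move through $X$ faster than a diffusion, and averaging along it may smooth $Y$-valued functions too slowly. We bound each defect by a power of an increment of entropy. The available entropy is at most $\log k$, so among about $\log\log k$ scales there is one at which both increments are $O(L_k)$.

\medskip Several of our tools come from earlier work. The use of reversible Markov chains and martingales in extension problems is due to Ball \cite{B}; see also Mendel and Naor \cite{MN}. The forward-backward martingale decomposition was brought to this subject by Naor, Peres, Schramm and Sheffield \cite{NPSS}. Bounding gradients by entropy increments is a method from the study of harmonic functions, see \cite{BDKY}. Gaining a factor of $\log\log k$ by a choice of scale is an idea from \cite{FHRT,LN}. What we add is the interpolated inequality of Proposition \ref{prop_exp}, and its use together with the rate-distortion function in Lemma \ref{lem_disp}.

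\medskip Section \ref{sec2} contains the martingale inequality. In Section \ref{sec3} we apply it to a random walk that lives at a single distance scale from the boundary, and in Section \ref{sec4} we patch the scales together and prove Theorem \ref{thm_avg}. The upper bounds and the two corollaries are deduced in Section \ref{sec5}, and the lower bounds are proved in Section \ref{sec6}.

\medskip All of our random variables take finitely many values. For a random vector $\xi$ we write $\|\xi\|_{L^2}=(\EE\|\xi\|^2)^{1/2}$. Conditional entropy is denoted by $H(\cdot|\cdot)$ and mutual information by $I(\cdot\,;\cdot)$, with natural logarithms. We use their elementary properties freely, see \cite{CT}.

\section{Martingales and entropy}
\label{sec2}

Consider a filtration $\cF_0\subseteq\ldots\subseteq\cF_t$ on a finite probability space, a random variable $Z$, and a random vector $\xi$ in a Banach space $Y$ that is measurable with respect to the algebra generated by $Z$ and $\cF_0$. Put
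$$ M_s=\EE[\xi\,|\,\cF_s]\qquad\text{and}\qquad J=H(Z|\cF_0)-H(Z|\cF_t). $$
Thus $J$ is the amount of information about $Z$ that the filtration reveals. We say that $Y$ has {\it entropy exponent} $b\in[0,1/2]$ with constant $B\geq1$ if, in every such situation,
\begin{equation} \sum_{s=1}^t\EE\|M_s-M_{s-1}\|\leq B\sqrt t\,(1+J)^b\,\|\xi\|_{L^2}. \label{eq_exp}\end{equation}

\begin{proposition} $ $
\begin{enumerate}
\item Every Banach space has entropy exponent $1/2$ with constant $2$.
\item For $2\leq r<\infty$, any $L_r$-space has entropy exponent $1/2-1/r$ with constant $2$.
\item For $1<r\leq2$, any $L_r$-space has entropy exponent $0$ with constant $(r-1)^{-1/2}$.
\end{enumerate}
\label{prop_exp}
\end{proposition}

\begin{proof} Let $\nu_s$ be the conditional law of $Z$ given $\cF_s$. Write $\xi=\psi(Z)$, where $\psi(z)$ is $\cF_0$-measurable for each $z$. Then
$$ M_s-M_{s-1}=\sum_z\left(\sqrt{\nu_s(z)}-\sqrt{\nu_{s-1}(z)}\right)\left(\sqrt{\nu_s(z)}+\sqrt{\nu_{s-1}(z)}\right)\psi(z). $$
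Since $\EE\sum_z\nu_s(z)\|\psi(z)\|^2=\EE\|\xi\|^2$ for every $s$, the Cauchy--Schwarz inequality gives
$$ \EE\|M_s-M_{s-1}\|\leq2\|\xi\|_{L^2}\left(\EE\sum_z\left(\sqrt{\nu_s(z)}-\sqrt{\nu_{s-1}(z)}\right)^2\right)^{1/2}. $$
The inequality $\log x\leq x-1$, applied to $x=\sqrt{\nu_{s-1}(z)/\nu_s(z)}$, shows that the last expectation is at most
$$ \EE\sum_z\nu_s(z)\log\frac{\nu_s(z)}{\nu_{s-1}(z)}=H(Z|\cF_{s-1})-H(Z|\cF_s). $$
These differences add up to $J$. By the Cauchy--Schwarz inequality in $s$,
\begin{equation} \sum_{s=1}^t\EE\|M_s-M_{s-1}\|\leq2\sqrt{tJ}\,\|\xi\|_{L^2}, \label{eq_infty}\end{equation}
which proves the first assertion.

\medskip For the other two assertions we approximate the values of $\xi$ by simple functions, and assume that $Y=\ell_r^n$. Fix the filtration and $Z$, and consider the linear map
$$ \xi\longmapsto(M_s-M_{s-1})_{s=1,\ldots,t}, $$
now with complex scalars. It is defined on $L^2(\ell_r^n)$ over the algebra generated by $Z$ and $\cF_0$. We view it as a map into $L^1(\ell_r^n)$ over the product of the probability space and the counting measure on $\{1,\ldots,t\}$. For $r=2$ its norm is at most $\sqrt t$, because martingale differences are orthogonal. For $r=\infty$ its norm is at most $2\sqrt{tJ}$, by (\ref{eq_infty}). By the Riesz--Thorin theorem for mixed norms \cite[Chapter 5]{BL}, for $2\leq r<\infty$ its norm is at most $\sqrt t\,(2\sqrt J)^{1-2/r}$. This proves the second assertion.

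\medskip Finally, let $1<r\leq2$. The sharp form of uniform convexity \cite{BCL} states that
$$ \|x+y\|_r^2+\|x-y\|_r^2\geq2\|x\|_r^2+2(r-1)\|y\|_r^2. $$
Hence $\tau\mapsto\|x+\tau y\|_r^2-(r-1)\tau^2\|y\|_r^2$ is convex. Writing $D(x)$ for the differential of $\|\cdot\|_r^2$ at $x$, we get $\|x+y\|_r^2\geq\|x\|_r^2+\langle D(x),y\rangle+(r-1)\|y\|_r^2$. Take $x=M_{s-1}$ and $y=M_s-M_{s-1}$. The linear term has mean zero, and therefore
$$ (r-1)\sum_{s=1}^t\EE\|M_s-M_{s-1}\|_r^2\leq\EE\|M_t\|_r^2\leq\EE\|\xi\|_r^2. $$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

{\it An example.} Let $Z$ be uniform on $\{-1,1\}^d$, let $\cF_s$ be generated by its first $s$ coordinates, and take $t=d$ and $\xi=Z\in\ell_r^d$. The left-hand side of (\ref{eq_exp}) equals $d$, while $\sqrt t\,\|\xi\|_{L^2}=d^{1/2+1/r}$ and $J=d\log2$. So the exponent $1/2-1/r$ cannot be lowered.

\section{Reversible random walks}
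\label{sec3}

In this section and the next, $X$ and $Y$ are Banach spaces. The dual space $X^*$ has entropy exponent $a$ with constant $A$, and $Y$ has entropy exponent $b$ with constant $B$. We are given maps $\Phi:V\to X$ and $f:\partial V\to Y$ satisfying the second condition in (\ref{eq_hyp}), and $\#\partial V\leq k$.

\medskip Let $R_0,R_1,\ldots$ be a stationary, reversible Markov chain on a subset $V'\subseteq V$, in which every state has positive probability. The chain need not be irreducible. Denote its transition matrix by $P$. We assume that $P(x,x)\geq1/2$ for all $x\in V'$, and that
\begin{equation} \|\Phi(R_1)-\Phi(R_0)\|\leq1\qquad\text{almost surely}. \label{eq_step}\end{equation}
We also assume that there are a number $\Delta\geq1$ and a map $\pi:V'\to\partial V$ with
\begin{equation} \|\Phi(x)-\Phi(\pi x)\|\leq\Delta\qquad\qquad(x\in V'). \label{eq_near}\end{equation}
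For an integer $t\geq1$ define
$$ u=f\circ\pi\qquad\text{and}\qquad u_t=\frac1t\sum_{s=t}^{2t-1}P^su. $$
Each value of $u_t$ is a convex combination of values of $f$. This section is devoted to the following:

\begin{proposition} For any integer $N\geq1$ there exists $t\geq1$ such that
\begin{align}
\EE\|u_t(R_1)-u_t(R_0)\|&\leq72AB\left(1+\frac{2\log k}N\right)^{a+b}, \label{eq_smooth}\\
\EE\|u_t(R_0)-u(R_0)\|&\leq2\cdot12^N\Delta. \label{eq_close}
\end{align}
\label{prop_walk}
\end{proposition}

The proof involves three functions. The first is the mean displacement
$$ \sigma(t)=\|\Phi(R_t)-\Phi(R_0)\|_{L^2}. $$
By stationarity and (\ref{eq_step}), it is subadditive, with $\sigma(0)=0$ and $\sigma(1)\leq1$. From (\ref{eq_hyp}) and (\ref{eq_near}),
\begin{equation} \|u(R_t)-u(R_0)\|_{L^2}\leq\sigma(t)+2\Delta. \label{eq_udisp}\end{equation}
The second function is
$$ \eta(t)=H(\pi R_t\,|\,R_0)\in[0,\log k]. $$
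It is non-decreasing, because $\eta(t+1)\geq H(\pi R_{t+1}\,|\,R_0,R_1)=\eta(t)$. The third is the {\it rate-distortion function}, defined for $\rho\geq\Delta$ by
$$ \vphi(\rho)=\min\left\{I(Z;R_0)\, ;\, Z\in\partial V,\ \|\Phi(Z)-\Phi(R_0)\|_{L^2}\leq\rho\right\}. $$
The minimum runs over all joint laws of $(R_0,Z)$ with the given first marginal. The choice $Z=\pi R_0$ is admissible, so the minimum is attained by compactness. The function $\vphi$ is non-increasing, with values in $[0,\log k]$.

\begin{lemma} For any $t\geq1$,
$$ \EE\|u_t(R_1)-u_t(R_0)\|\leq3B\cdot\frac{\sigma(2t)+2\Delta}{\sqrt t}\cdot\big(1+\eta(2t)-\eta(t)\big)^b. $$
\label{lem_grad}
\end{lemma}

\begin{proof} Apply (\ref{eq_exp}) with $\cF_s$ generated by $R_0,\ldots,R_s$ for $0\leq s\leq t$, and with
$$ Z=\pi R_{2t},\qquad\xi=f(Z)-u(R_0). $$
By the Markov property, $J=\eta(2t)-\eta(t)$. Writing $v_s=P^{2t-s}u$, we have $M_s-M_{s-1}=v_s(R_s)-Pv_s(R_{s-1})$. By stationarity and (\ref{eq_udisp}),
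\begin{equation} \sum_{s=1}^t\EE\|v_s(R_1)-Pv_s(R_0)\|\leq B\sqrt t\,(1+J)^b\,(\sigma(2t)+2\Delta). \label{eq_vs}\end{equation}
The chain stays put with probability at least $1/2$. Hence any function $v$ satisfies $\EE\|v(R_0)-Pv(R_0)\|\leq2\EE\|v(R_1)-Pv(R_0)\|$, and consequently
$$ \EE\|v(R_1)-v(R_0)\|\leq3\EE\|v(R_1)-Pv(R_0)\|. $$
Since $u_t$ is the average of $v_1,\ldots,v_t$, the lemma follows from (\ref{eq_vs}).
\end{proof}

It remains to control the ratio $\sigma(t)/\sqrt t$. We do so by applying (\ref{eq_exp}) to a random linear functional that detects the displacement. The functional is chosen by looking at the two endpoints of the walk at resolution $\rho$ only, and so the walk carries little information about it.

\begin{lemma} For any $t\geq1$ and $\rho\geq\Delta$,
$$ \sigma(t)\leq4\rho+1+2A\sqrt t\,\big(1+\vphi(\rho)-\vphi(\rho+\sigma(t))\big)^a. $$
\label{lem_disp}
\end{lemma}

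\begin{proof} Take a joint law that attains $\vphi(\rho)$, and regard it as a random mapping from $V'$ to $\partial V$. Given the walk, apply this mapping independently to $R_0$ and to $R_t$, and call the results $Z_0$ and $Z_1$. By reversibility, the law of the sequence
\begin{equation} (Z_0,R_0,R_1,\ldots,R_t,Z_1) \label{eq_seq}\end{equation}
is unchanged when the order is reversed. Choose an $X^*$-valued function $\xi$ of $(Z_0,Z_1)$ with $\|\xi\|_{L^2}\leq1$ and
$$ \EE\langle\xi,\Phi(Z_1)-\Phi(Z_0)\rangle=\|\Phi(Z_1)-\Phi(Z_0)\|_{L^2}\geq\sigma(t)-2\rho. $$
Replacing $Z_0,Z_1$ by $R_0,R_t$ in the bracket costs at most $2\rho$. Thus
\begin{equation} \EE\langle\xi,\Phi(R_t)-\Phi(R_0)\rangle\geq\sigma(t)-4\rho. \label{eq_detect}\end{equation}
For $s=1,\ldots,t$ put
$$ m_s=\Phi(R_s)-P\Phi(R_{s-1}),\qquad\tilde m_s=\Phi(R_{s-1})-P\Phi(R_s), $$
and let $g=P\Phi-\Phi$. By (\ref{eq_step}) we have $\|g\|\leq1$ and $\|m_s\|,\|\tilde m_s\|\leq2$. The differences $m_s-\tilde m_s$ telescope, and
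\begin{equation} 2\big(\Phi(R_t)-\Phi(R_0)\big)=\sum_{s=1}^tm_s-\sum_{s=1}^t\tilde m_s+g(R_0)-g(R_t). \label{eq_fb}\end{equation}

Let $\cF_s$ be generated by $Z_0,R_0,\ldots,R_s$, and let $M_s=\EE[\xi|\cF_s]$. The vector $m_s$ is $\cF_s$-measurable and $\EE[m_s|\cF_{s-1}]=0$. Hence $\EE\langle\xi,m_s\rangle=\EE\langle M_s-M_{s-1},m_s\rangle$. Applying (\ref{eq_exp}) in $X^*$ with $Z=Z_1$, we obtain
\begin{equation} \left|\EE\Big\langle\xi,\sum_{s=1}^tm_s\Big\rangle\right|\leq2\sum_{s=1}^t\EE\|M_s-M_{s-1}\|\leq2A\sqrt t\,(1+J)^a. \label{eq_forward}\end{equation}
The sequence (\ref{eq_seq}) has the Markov property, so
$$ J=H(Z_1|R_0)-H(Z_1|R_t)=I(Z_1;R_t)-I(Z_1;R_0). $$
Here $I(Z_1;R_t)=\vphi(\rho)$. Moreover $\|\Phi(Z_1)-\Phi(R_0)\|_{L^2}\leq\rho+\sigma(t)$, so the pair $(R_0,Z_1)$ competes in the definition of $\vphi(\rho+\sigma(t))$. Therefore
$$ J\leq\vphi(\rho)-\vphi(\rho+\sigma(t)). $$
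The bound (\ref{eq_forward}) holds for every function $\xi$ of $(Z_0,Z_1)$ with $\|\xi\|_{L^2}\leq1$. By reversing (\ref{eq_seq}), we see that it also holds with $\tilde m_s$ in place of $m_s$. Now pair (\ref{eq_fb}) with $\xi$ and use (\ref{eq_detect}), to get
$$ 2(\sigma(t)-4\rho)\leq4A\sqrt t\,(1+J)^a+2. $$
This is the desired inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_walk}] Set $\rho_i=12^i\Delta$. For $i=0,\ldots,N-1$, let $t_i$ be the least $t$ with $\sigma(t)\geq10\rho_i$.

Suppose first that some $t_i$ does not exist, so that $\sigma(t)<10\rho_i$ for all $t$. Then (\ref{eq_close}) holds for every $t$, by (\ref{eq_udisp}). The bound in Lemma \ref{lem_grad} tends to zero as $t\to\infty$, so (\ref{eq_smooth}) holds for large $t$.

Suppose now that all of the $t_i$ exist. Since $\sigma$ is subadditive and $\sigma(1)\leq1\leq\rho_i$,
\begin{equation} \sigma(s)\leq11\rho_i\quad\text{for }s\leq t_i,\qquad\qquad\sigma(s)\leq22\rho_i\quad\text{for }s\leq2t_i. \label{eq_sigma}\end{equation}
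In particular $t_{i+1}>2t_i$ whenever $i<N-1$, and $\rho_i+\sigma(t_i)\leq\rho_{i+1}$ for all $i$. By the monotonicity of $\vphi$ and $\eta$,
$$ \sum_{i=0}^{N-1}\big[\vphi(\rho_i)-\vphi(\rho_i+\sigma(t_i))\big]+\sum_{i=0}^{N-1}\big[\eta(2t_i)-\eta(t_i)\big]\leq2\log k, $$
and all of the brackets are non-negative. Fix an index $i$ for which both brackets are at most $(2\log k)/N$. Write $t=t_i$ and $\Gamma=1+(2\log k)/N$. Lemma \ref{lem_disp} gives
$$ 10\rho_i\leq\sigma(t)\leq5\rho_i+2A\sqrt t\,\Gamma^a, $$
whence $\rho_i/\sqrt t\leq A\Gamma^a$. By Lemma \ref{lem_grad} and (\ref{eq_sigma}),
$$ \EE\|u_t(R_1)-u_t(R_0)\|\leq3B\cdot\frac{24\rho_i}{\sqrt t}\cdot\Gamma^b\leq72AB\,\Gamma^{a+b}. $$
Finally, by (\ref{eq_udisp}) and (\ref{eq_sigma}),
$$ \EE\|u_t(R_0)-u(R_0)\|\leq\max_{s<2t}\EE\|u(R_s)-u(R_0)\|\leq24\rho_i\leq2\cdot12^N\Delta. $$
\end{proof}

\section{Patching the scales together}
\label{sec4}

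In this section we prove Theorem \ref{thm_avg}. We keep the general spaces $X$ and $Y$ of Section \ref{sec3}, and we assume both conditions in (\ref{eq_hyp}).

\begin{proposition} Suppose that $\ell_e=1$ for all $e\in E$. Then for any integer $N\geq1$ there is a Markov extension operator $T$ with
$$ \sum_{e\in E}\mu_e\|\nabla Tf(e)\|\leq\left[2+288AB\left(1+\frac{2\log k}N\right)^{a+b}+32\cdot12^N\right]\sum_{e\in E}\mu_e. $$
\label{prop_patch}
\end{proposition}

\begin{proof} Let $\delta(x)$ be the graph distance from $x$ to $\partial V$, let $\pi x$ be a nearest boundary point, and put $u=f\circ\pi$. Set $\tau_0=0$, and $\tau_j=2^{j-1}$ for $j\geq1$. For $j\geq0$, consider the function on $[0,\infty)$ that equals $1$ at $\tau_j$, vanishes at the other $\tau_i$, and is affine between consecutive nodes. Let $\chi_j:V\to[0,1]$ be its composition with $\delta$. Then $\sum_j\chi_j=1$, and $\chi_0$ is the indicator function of $\partial V$.

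Let $E_j$ be the set of edges that have an endpoint at which $\chi_j\neq0$, and let $V_j$ be the set of all endpoints of these edges. The values of $\delta$ at the two ends of an edge lie in a common interval $[\tau_i,\tau_{i+1}]$. Hence each edge belongs to at most two of the sets $E_j$. Moreover, for $j\geq1$,
\begin{equation} \delta\leq2^j\quad\text{on }V_j,\qquad\qquad|\nabla\chi_j|\leq2^{2-j}\quad\text{on }E. \label{eq_layer}\end{equation}

Fix $j\geq1$ with $E_j\neq\emptyset$, and write $\mu(E_j)=\sum_{e\in E_j}\mu_e$. Choose an edge $e\in E_j$ with probability $\mu_e/\mu(E_j)$, and let $R_0$ and $R_1$ be independent, uniformly chosen endpoints of $e$. The law of $(R_0,R_1)$ is symmetric. It therefore defines a stationary, reversible Markov chain on $V_j$, for which $P(x,x)\geq1/2$. Condition (\ref{eq_step}) holds by (\ref{eq_hyp}), and condition (\ref{eq_near}) holds with $\Delta=2^j$ by (\ref{eq_layer}). Let $v_j:V_j\to Y$ be the function $u_t$ provided by Proposition \ref{prop_walk}. With $\Gamma=1+(2\log k)/N$, the conclusions of that proposition read
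\begin{align}
\sum_{e\in E_j}\mu_e\|\nabla v_j(e)\|&\leq144AB\,\Gamma^{a+b}\mu(E_j), \label{eq_j1}\\
\sum_{e\in E_j}\mu_e\sum_{x\in e}\|v_j(x)-u(x)\|&\leq4\cdot12^N2^j\mu(E_j), \label{eq_j2}
\end{align}
where $x\in e$ means that $x$ is an endpoint of $e$. Put $v_0=u$ and $F=\sum_{j\geq0}\chi_jv_j$. Then $F=f$ on $\partial V$, and each $F(x)$ is a convex combination of values of $f$. The coefficients of these combinations define a Markov extension operator $T$ with $Tf=F$.

For an edge $e$ from $x$ to $y$ we have $\sum_j\nabla\chi_j(e)=0$, and hence
$$ \nabla F(e)=\sum_{j\, ;\, e\in E_j}\Big[\chi_j(y)\nabla v_j(e)+\nabla\chi_j(e)\big(v_j(x)-u(x)\big)\Big]. $$
The term with $j=0$ equals $\chi_0(y)\nabla u(e)$. It vanishes unless $y\in\partial V$, in which case $\pi x$ is within distance $2$ of $y$. So its norm is at most $2$. By (\ref{eq_layer}), (\ref{eq_j1}) and (\ref{eq_j2}), the remaining terms contribute to $\sum_e\mu_e\|\nabla F(e)\|$ at most
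$$ \left(144AB\,\Gamma^{a+b}+16\cdot12^N\right)\sum_{j\geq1}\mu(E_j). $$
Since $\sum_j\mu(E_j)\leq2\sum_e\mu_e$, the proposition is proven.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_avg}] Apply Proposition \ref{prop_exp} to $X^*$ and to $Y$. We may take
$$ a=\frac1{\min\{p,2\}}-\frac12,\qquad b=\frac12-\frac1{\max\{r,2\}},\qquad AB\leq4\left(\frac{\max\{p-1,1\}}{\min\{r-1,1\}}\right)^{1/2}, $$
so that $a+b=\gamma\in[0,1]$.

Multiplying $\Phi$, $f$ and $\ell$ by a common factor, we may assume that $\ell_e\geq1$ for all $e$. Subdivide each edge $e$ into $n_e=\lceil\ell_e\rceil\leq2\ell_e$ edges. Give each of the new edges length $1$ and mass $\mu_e/n_e$, and extend $\Phi$ affinely along $e$. Conditions (\ref{eq_hyp}) continue to hold. For any function $F$ on the subdivided graph,
$$ \mu_e\frac{\|\nabla F(e)\|}{\ell_e}\leq2\sum_{e'\subseteq e}\frac{\mu_e}{n_e}\|\nabla F(e')\|. $$
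We apply Proposition \ref{prop_patch} to the subdivided graph, and restrict the resulting operator to $V$.

It remains to choose $N$. If $\gamma=0$, take $N=1$. Otherwise take $N=\lceil(\gamma/6)\log\log k\rceil$. Since $\log12<3$ and $\sqrt{\log k}\leq L_k$,
$$ 12^N\leq12(\log k)^{\gamma/2}\leq12L_k^\gamma,\qquad\quad\left(1+\frac{2\log k}N\right)^\gamma\leq\left(\frac{13L_k}\gamma\right)^\gamma\leq20L_k^\gamma. $$
This proves (\ref{eq_avg}).
\end{proof}

\section{Duality}
\label{sec5}

The operator in Theorem \ref{thm_avg} depends on the function being extended. The next lemma removes this dependence. It is a change-of-density argument, of the kind used by Englert and R\"acke \cite{ER} for oblivious routing.

\begin{lemma} Fix a weighted graph, a boundary, $1<p<\infty$ and $\Lambda>0$. Let $\cT$ be a convex set of linear extension operators that preserve constants. Suppose that for any $n$, any $\Phi:V\to\ell_p^n$, and any positive numbers $\mu_e$ and $\ell_e\geq\|\nabla\Phi(e)\|_p$, there is $T\in\cT$ with
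$$ \sum_{e\in E}\mu_e\frac{\|\nabla T(\Phi|_{\partial V})(e)\|_p}{\ell_e}\leq\Lambda\sum_{e\in E}\mu_e. $$
Then $\inf_{T\in\cT}\|T\|\leq\Lambda$.
\label{lem_minimax}
\end{lemma}

\begin{proof} Fix $x_0\in V$. For $T\in\cT$,
$$ \|T\|=\max_{F,h}\ \sum_{e\in E}W_e\,h(e)\,\nabla T(F|_{\partial V})(e), $$
where $F(x_0)=0$, $\|F\|_{\dot W^{1,p}(V)}\leq1$ and $\sum_eW_e|h(e)|^q\leq1$. The sum is affine in $T$ and linear in the tensor $F\otimes h$. The convex hull of these tensors is a compact subset of a finite-dimensional space. By the minimax theorem, it suffices to consider a single convex combination $\sum_{i=1}^n\alpha_iF_i\otimes h_i$, and to find $T\in\cT$ for which the corresponding sum is at most $\Lambda$, up to an arbitrarily small error. Put
$$ \Phi=(\alpha_i^{1/p}F_i)_{i\leq n}:V\to\ell_p^n,\qquad\qquad\Psi=(\alpha_i^{1/q}h_i)_{i\leq n}:E\to\ell_q^n. $$
Then $\sum_eW_e\|\nabla\Phi(e)\|_p^p\leq1$ and $\sum_eW_e\|\Psi(e)\|_q^q\leq1$. For $\eps>0$ let
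$$ \ell_e=\|\nabla\Phi(e)\|_p+\eps,\qquad\qquad\mu_e=W_e\,\ell_e\,(\|\Psi(e)\|_q+\eps). $$
By H\"older's inequality, $\sum_e\mu_e\leq1+O(\eps)$. For the operator $T$ given by the hypothesis, the sum in question is
$$ \sum_{e\in E}W_e\big\langle\Psi(e),\nabla T(\Phi|_{\partial V})(e)\big\rangle\leq\sum_{e\in E}\mu_e\frac{\|\nabla T(\Phi|_{\partial V})(e)\|_p}{\ell_e}\leq\Lambda(1+O(\eps)). $$
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_main}] The Markov extension operators form a compact convex set $\cT$. Apply Theorem \ref{thm_avg} with $r=p$, with $X=Y=\ell_p^n$, and with $f=\Phi|_{\partial V}$. In this case $\gamma=|1/2-1/p|$ and $C_{p,p}\leq C\sqrt{\max\{p,q\}}$. Thus the hypothesis of Lemma \ref{lem_minimax} holds with $\Lambda=C_{p,p}L_k^\gamma$. The infimum in that lemma is attained, by compactness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_minor}] We use the following theorem of Lee and Naor \cite{LN}. Suppose that $G$ does not have the complete graph on $\kappa$ vertices as a minor, and equip $V$ with the shortest-path metric determined by arbitrary positive edge lengths $\ell_e$. Then any $1$-Lipschitz map from a subset of $V$ to a Banach space extends to a $C\kappa^2$-Lipschitz map on $V$.

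Fix $z_0\in\partial V$. Apply this theorem to the map that sends $z\in\partial V$ to the functional $f\mapsto f(z)-f(z_0)$, viewed as an element of the dual of the space of Lipschitz functions on $\partial V$ modulo constants. Let $x\mapsto\zeta_x$ be the extension, and put $Tf(x)=f(z_0)+\zeta_x(f)$. This linear extension operator preserves constants, and it multiplies Lipschitz constants by at most $C\kappa^2$. The same is then true for vector-valued $f$, as one sees by composing $f$ with linear functionals. Hence Lemma \ref{lem_minimax} applies with $\Lambda=C\kappa^2$, where $\cT$ consists of all linear extension operators that preserve constants. This proves the first assertion.

A minor-closed family that omits some graph also omits a complete graph. The second assertion therefore follows from the first one and from the lower bound in Theorem \ref{thm_main}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_lip}] Let $f$ be the given map on $S$, and let $V$ be a finite set with $S\subseteq V\subseteq\cM$. Consider the complete graph on $V$, with $\partial V=S$, and let $\ell_e$ be the distance between the endpoints of $e$. Let $\Phi$ be the inclusion of $V$ in $L_p$ or, for a general metric space, an isometric embedding of $V$ in $\ell_\infty^{\#V}$.

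The left-hand side of (\ref{eq_avg}) is continuous, convex in $T$ and linear in $\mu$. By Theorem \ref{thm_avg} and continuity, its minimum over the Markov extension operators is at most $C_{p,r}L_k^\gamma$ for every probability measure $\mu$ on $E$. By the minimax theorem, a single $T$ works for all $\mu$. This means that $Tf$ is $C_{p,r}L_k^\gamma$-Lipschitz on $V$. The values of $Tf$ lie in the convex hull of $f(S)$, which is compact. Tychonoff's theorem now produces an extension to all of $\cM$ with the same Lipschitz constant.
\end{proof}

The following argument adapts the passage from Lipschitz extension to vertex sparsifiers in \cite{MM}.

\begin{proof}[Proof of Corollary \ref{cor_pairs}] Assume that $\#\partial V\geq2$, and write $\Lambda=C_{p,p}L_k^{|1/2-1/p|}$. For $f:\partial V\to\RR$ let $d(f)$ be the vector with coordinates $|f(z)-f(w)|^p$. Let $\cC$ be the convex hull of the vectors $d(f)$ with $\|f\|_{\dot W^{1,p}(\partial V)}=1$. This set is compact.

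We claim that no vector of $\cC$ is dominated, coordinate by coordinate, by a vector of $(2\Lambda)^{-p}\cC$. Otherwise, there are two convex combinations with
$$ \sum_i\alpha_id(f_i)\leq(2\Lambda)^{-p}\sum_j\beta_jd(g_j), $$
where all of the $f_i$ and $g_j$ have trace seminorm one. Let $G_j$ be an optimal extension of $g_j$, and form the $\ell_p$-valued maps $f=(\alpha_i^{1/p}f_i)_i$ and $\Phi=(\beta_j^{1/p}G_j)_j$. Then $f=\psi\circ\Phi$ on $\partial V$, for a map $\psi$ on $\Phi(\partial V)$ with Lipschitz constant at most $1/(2\Lambda)$. By Theorem \ref{thm_lip} we may extend $\psi$ to a $(1/2)$-Lipschitz map on $\ell_p$. The coordinates of $\psi\circ\Phi$ extend the functions $\alpha_i^{1/p}f_i$, so
$$ 1=\sum_i\alpha_i\leq\sum_{e\in E}W_e\|\nabla(\psi\circ\Phi)(e)\|_p^p\leq2^{-p}\sum_{e\in E}W_e\|\nabla\Phi(e)\|_p^p=2^{-p}. $$
This contradiction proves the claim.

Consequently, a linear functional $\omega$ strictly separates $(2\Lambda)^{-p}\cC$ from the sum of $\cC$ and the non-negative orthant. Its coefficients $\omega_{zw}$ are non-negative, and $\min_{\cC}\omega>(2\Lambda)^{-p}\max_{\cC}\omega$. We normalize so that $\min_{\cC}\omega=1$, and the corollary follows.
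\end{proof}

\section{Lower bounds}
\label{sec6}

We construct a graph on which any linear extension operator, when applied to linear boundary data and averaged, gives rise to an approximate projection onto a badly complemented subspace of $\ell_p^{2d}$. The subspace goes back to Sobczyk \cite{S}. Linearization by averaging is the method behind the lower bounds in \cite{JL,JLS,MM}.

\medskip Let $1<p<\infty$, let $d$ be a power of $2$, and let $U$ be a symmetric $d\times d$ Hadamard matrix. Thus $U_{ij}=\pm1$, and $U^2$ is $d$ times the identity. Write $\mathbf e_1,\ldots,\mathbf e_d$ for the standard basis of $\RR^d$. Set
$$ n=\lceil4d(8d)^q\rceil,\qquad m=\lceil n^{2q}\rceil,\qquad\partial V=\{1,\ldots,m\}^d,\qquad\Omega=\partial V\times\{1,\ldots,n\}^d. $$
The vertex set $V$ is the disjoint union of $\partial V$ and $\Omega$. There are three kinds of oriented edges, and an edge is present whenever both of its endpoints belong to $V$:
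\begin{enumerate}
\item For $i=1,\ldots,d$, the edges of class $\mathcal A_i$ lead from $(y,u)$ to $(y+\mathbf e_i,\,u-U\mathbf e_i)$. Their weight is $d^{-p/2}/\#\Omega$.
\item For $j=1,\ldots,d$, the edges of class $\mathcal B_j$ lead from $(y,u)$ to $(y,\,u+\mathbf e_j)$. Their weight is $1/\#\Omega$.
\item The {\it vertical} edges lead from $y\in\partial V$ to $(y,u)\in\Omega$. Their weight is $(nd)^{-p}/\#\Omega$.
\end{enumerate}
The graph is connected. Each class contains at most $\#\Omega$ edges, and so does the set of vertical edges.

\begin{proposition} Any linear extension operator $T$ on this graph satisfies $\|T\|\geq\frac16d^{|1/2-1/p|}$.
\label{prop_lower}
\end{proposition}

\begin{proof} Write $\lambda=\|T\|$. We may assume that $\lambda\leq\sqrt d$. For $\alpha\in\RR^d$ let $f_\alpha(y)=\langle\alpha,y\rangle$ on $\partial V$. For any $\beta\in\RR^d$ we may extend $f_\alpha$ by setting $F(y,u)=\langle\alpha,y\rangle+\langle\beta,u\rangle$. The gradient of $F$ equals $(\alpha-U\beta)_i$ on $\mathcal A_i$ and $\beta_j$ on $\mathcal B_j$. On the vertical edges its absolute value is at most $nd\|\beta\|_p$. Taking first $\beta=0$, and then $\alpha=U\beta$, we find that
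\begin{equation} \|f_\alpha\|_{\dot W^{1,p}(\partial V)}\leq\frac{\|\alpha\|_p}{\sqrt d},\qquad\qquad\|f_{U\beta}\|_{\dot W^{1,p}(\partial V)}\leq2\|\beta\|_p. \label{eq_two}\end{equation}
Since $T$ is linear, we may define $d\times d$ matrices $\mathsf A$ and $\mathsf B$ by
$$ (\mathsf A\alpha)_i=\frac1{\#\Omega}\sum_{e\in\mathcal A_i}\nabla Tf_\alpha(e),\qquad\qquad(\mathsf B\alpha)_j=\frac1{\#\Omega}\sum_{e\in\mathcal B_j}\nabla Tf_\alpha(e). $$
By H\"older's inequality, both $\|\mathsf A\alpha\|_p/\sqrt d$ and $\|\mathsf B\alpha\|_p$ are at most $\|Tf_\alpha\|_{\dot W^{1,p}(V)}$. Hence, by (\ref{eq_two}),
\begin{equation} \|\mathsf AU\|_{\ell_p\to\ell_p}\leq2\lambda\sqrt d,\qquad\qquad\|\mathsf B\|_{\ell_p\to\ell_p}\leq\lambda/\sqrt d. \label{eq_norms}\end{equation}

We claim that
\begin{equation} (\mathsf A+U\mathsf B)_{ii}\geq1/2\qquad\qquad(i=1,\ldots,d). \label{eq_diag}\end{equation}
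Fix $i$ and put $g=Tf_{\mathbf e_i}$. By (\ref{eq_two}), $\|g\|_{\dot W^{1,p}(V)}\leq\lambda/\sqrt d\leq1$. Let $\Omega'$ consist of the points of $\Omega$ in which none of the $2d$ coordinates takes its least or its greatest value. Then $\#(\Omega\setminus\Omega')\leq\eps\#\Omega$, where $\eps=4d/n\leq(8d)^{-q}$. We evaluate the quantity
$$ \Sigma=\frac1{\#\Omega}\sum_{(y,u)\in\Omega'}\big[g(y+\mathbf e_i,u)-g(y,u)\big] $$
in two ways.

First, we may walk from $(y,u)\in\Omega'$ to $(y+\mathbf e_i,u)$ inside $\Omega$ by taking one edge of $\mathcal A_i$, followed by one edge of $\mathcal B_j$ in the direction $U_{ji}$ for each $j=1,\ldots,d$. As $(y,u)$ ranges over $\Omega'$, each of these $d+1$ steps runs through distinct edges of its class, and omits at most $\eps\#\Omega$ of them. By H\"older's inequality, the omitted edges of $\mathcal A_i$ contribute at most $\eps^{1/q}\sqrt d$ to $\mathsf A_{ii}$, and the omitted edges of $\mathcal B_j$ contribute at most $\eps^{1/q}$ to $\mathsf B_{ji}$. Therefore
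$$ |\Sigma-(\mathsf A+U\mathsf B)_{ii}|\leq2d\eps^{1/q}\leq1/4. $$

Second, write $g(y,u)=y_i+w(y,u)$. Since $g(y)=y_i$ on $\partial V$, the function $w$ is the gradient of $g$ on the vertical edges. So the average of $|w|^p$ over $\Omega$ is at most $(nd)^p$. The contribution of $w$ to $\Sigma$ telescopes in the variable $y_i$, leaving two sums with at most $\#\Omega/m$ terms each. By H\"older's inequality again,
$$ \Sigma\geq1-\eps-2m^{-1/q}nd\geq1-2\eps\geq3/4. $$
This proves (\ref{eq_diag}).

\medskip Let $\theta=|1/2-1/p|$, and let $\mathsf C$ be any $d\times d$ matrix. Each column of $\mathsf C$ has $\ell_1$-norm at most $d^{1/q}\|\mathsf C\|_{\ell_p\to\ell_p}$, and each row has $\ell_1$-norm at most $d^{1/p}\|\mathsf C\|_{\ell_p\to\ell_p}$. Since $\min\{1/p,1/q\}=1/2-\theta$,
$$ |\Tr(\mathsf CU)|\leq\sum_{i,j}|\mathsf C_{ij}|\leq d^{3/2-\theta}\|\mathsf C\|_{\ell_p\to\ell_p}. $$
From (\ref{eq_diag}) and (\ref{eq_norms}) we conclude that
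$$ \frac d2\leq\frac1d\Tr\big((\mathsf AU)U\big)+\Tr(\mathsf BU)\leq3\lambda d^{1-\theta}. $$
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_main}] In the above graph, $\log\#\partial V=d\log m\leq Cq^2d\log(2d)$. When $k$ is large, we may thus choose $d$ so that $\#\partial V\leq k$ and $d\geq c_pL_k$, and apply Proposition \ref{prop_lower}. For the remaining values of $k$ it suffices to note that any extension operator has norm at least one when $\#\partial V\geq2$.
\end{proof}

For completeness we also recall why Theorem \ref{thm_lip} is sharp; compare \cite{MM}.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_lip}] Let $1\leq p\leq2$. By Kashin's theorem \cite{K}, there is a $d$-dimensional subspace $Y\subseteq\RR^{2d}$ on which $\|y\|_1\geq c\sqrt d\,\|y\|_2$, where $c>0$ is universal. Hence $\|y\|_p\geq c'd^{1/p-1/2}\|y\|_2$ on $Y$. Let $Q\subseteq Y$ be the Euclidean ball of radius $6\sqrt d$ about the origin, and let $S$ be a maximal $1$-separated subset of $Q$ in the Euclidean metric. Then $\#S\leq(18\sqrt d)^d$. The identity map from $S\subseteq\ell_p^{2d}$ to $(Y,\|\cdot\|_2)$ has Lipschitz constant at most $d^{1/2-1/p}/c'$.

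Suppose that $F:\ell_p^{2d}\to(Y,\|\cdot\|_2)$ extends this map, with Lipschitz constant $\lambda\leq1$. Then $\|F(y)-y\|_2\leq\sqrt{2d}+1$ on $Q$. After a slight mollification, $F$ is smooth, is still $\lambda$-Lipschitz, and satisfies $\|F(y)-y\|_2\leq3\sqrt d$ on $Q$. By the divergence theorem, the average over $Q$ of the divergence of $F|_Y$ is at least
$$ d-3\sqrt d\cdot\frac d{6\sqrt d}=\frac d2. $$
Since $F$ takes values in $Y$, this divergence equals $\sum_{i=1}^{2d}\partial_iF_i\leq2d\lambda$. Thus $\lambda\geq1/4$, and the extension loses a factor of at least $c'd^{1/p-1/2}/4$. For large $k$ we may take $d$ comparable to $L_k$, while for bounded $k$ there is nothing to prove.
\end{proof}

\bigskip \noindent {\it Remarks.}\nopagebreak
\begin{enumerate}
\item The lower bound in Theorem \ref{thm_main} holds already for graphs of maximal degree $3$ in which all weights are equal. Indeed, replace each vertex $x$ by a path with $\deg(x)$ vertices, one of which represents $x$. Replace each edge $e$ by a path of $\lceil MW_e^{-1/(p-1)}\rceil$ edges, and attach these long paths at distinct vertices. Give every edge the weight $M^{p-1}$. Linear interpolation along the long paths does not increase the seminorm. By H\"older's inequality, restriction to the representatives increases it by a factor that tends to one as $M\to\infty$.
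\item The extreme cases $p=1$ and $p=\infty$ of Theorem \ref{thm_main} are not settled here. For arbitrary Banach spaces $X$ and $Y$, our argument applies with $a=b=1/2$, and it recovers the bound $CL_k$ of Lee and Naor \cite{LN} for Banach-valued Lipschitz extension. The best lower bound that we know for that problem is $c\sqrt{\log k}$, from \cite{NR}.
\item We do not know whether Theorem \ref{thm_lip} is sharp when $p<2<r$, or whether Corollary \ref{cor_pairs} is sharp. We have not determined the optimal dependence of the constants on $p$.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{B} Ball, K., {\it Markov chains, Riesz transforms and Lipschitz maps.} Geom. Funct. Anal., Vol. 2, (1992), 137--172.

\bibitem{BCL} Ball, K., Carlen, E. A., Lieb, E. H., {\it Sharp uniform convexity and smoothness inequalities for trace norms.} Invent. Math., Vol. 115, (1994), 463--482.

\bibitem{BDKY} Benjamini, I., Duminil-Copin, H., Kozma, G., Yadin, A., {\it Disorder, entropy and harmonic functions.} Ann. Probab., Vol. 43, (2015), 2332--2373.

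\bibitem{BL} Bergh, J., L\"ofstr\"om, J., {\it Interpolation spaces. An introduction.} Springer, 1976.

\bibitem{CI} Carruth, J., Israel, A., {\it The Sobolev extension problem on trees and in the plane.} arXiv:2406.12097, (2024).

\bibitem{CT} Cover, T. M., Thomas, J. A., {\it Elements of information theory.} Second edition, Wiley, 2006.

\bibitem{ER} Englert, M., R\"acke, H., {\it Oblivious routing for the $L_p$-norm.} Proc. 50th IEEE Symposium on Foundations of Computer Science, (2009), 32--40.

\bibitem{FHRT} Fakcharoenphol, J., Harrelson, C., Rao, S., Talwar, K., {\it An improved approximation algorithm for the $0$-extension problem.} Proc. 14th ACM-SIAM Symposium on Discrete Algorithms, (2003), 257--265.

\bibitem{FK} Fefferman, C., Klartag, B., {\it Linear extension operators for Sobolev spaces on radially-symmetric binary trees.} Adv. Nonlinear Stud., Vol. 23, (2023).

\bibitem{JL} Johnson, W. B., Lindenstrauss, J., {\it Extensions of Lipschitz mappings into a Hilbert space.} Contemp. Math., Vol. 26, (1984), 189--206.

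\bibitem{JLS} Johnson, W. B., Lindenstrauss, J., Schechtman, G., {\it Extensions of Lipschitz maps into Banach spaces.} Israel J. Math., Vol. 54, (1986), 129--138.

\bibitem{K} Kashin, B. S., {\it Diameters of some finite-dimensional sets and classes of smooth functions.} Izv. Akad. Nauk SSSR Ser. Mat., Vol. 41, (1977), 334--351.

\bibitem{LN} Lee, J. R., Naor, A., {\it Extending Lipschitz functions via random metric partitions.} Invent. Math., Vol. 160, (2005), 59--95.

\bibitem{L} Lewis, D. R., {\it Finite dimensional subspaces of $L_p$.} Studia Math., Vol. 63, (1978), 207--212.

\bibitem{MM} Makarychev, K., Makarychev, Y., {\it Metric extension operators, vertex sparsifiers and Lipschitz extendability.} Israel J. Math., Vol. 212, (2016), 913--959.

\bibitem{MP} Marcus, M. B., Pisier, G., {\it Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes.} Acta Math., Vol. 152, (1984), 245--301.

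\bibitem{MN} Mendel, M., Naor, A., {\it Spectral calculus and Lipschitz extension for barycentric metric spaces.} Anal. Geom. Metr. Spaces, Vol. 1, (2013), 163--199.

\bibitem{NPSS} Naor, A., Peres, Y., Schramm, O., Sheffield, S., {\it Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces.} Duke Math. J., Vol. 134, (2006), 165--197.

\bibitem{NR} Naor, A., Rabani, Y., {\it On Lipschitz extension from finite subsets.} Israel J. Math., Vol. 219, (2017), 115--161.

\bibitem{S} Sobczyk, A., {\it Projections in Minkowski and Banach spaces.} Duke Math. J., Vol. 8, (1941), 78--106.

\bibitem{YYZ} Yang, D., Yuan, W., Zhao, Y., {\it Planar Sobolev extension and trace.} arXiv:2612.16956, (2026).

\end{thebibliography}
\end{document}
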